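\documentclass[11pt]{article}
\usepackage[top=2cm,bottom=2.5cm,right=2.5cm,left=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\z}{\mathfrak{z}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title{On the effect of gauge fluctuations on the order of the Higgs transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the lattice gauge-Higgs model with gauge coupling $g$ and quartic coupling $\lambda$. Landau theory predicts a continuous phase transition for this model. Coleman and Weinberg (1973) in dimension four, and Halperin, Lubensky and Ma (1974) in dimension three, argued that the fluctuations of the gauge field make it \textit{first order}. We prove this for small $g$, in a range that contains the Coleman-Weinberg regime $\lambda=O(g^4)$: it is $0<\lambda\leq g^{4-\alpha}$ in dimensions two and three, and $0<\lambda\leq\alpha g^4\log(1/g)$ in dimension four, for some $\alpha>0$. Phase coexistence is obtained for every compact connected gauge group and every representation without invariant vectors. For a class that includes scalar electrodynamics and the electroweak model, we also show that the predicted location and size of the jump are asymptotically exact.

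We treat the gauge field as a noise in the interaction, which raises the temperature by an amount that depends on the state of the system. This point of view comes from a work of Guillin, Le Bris and Monmarch\'e on the Random Batch Method. Here the map from the effective temperature to the true one fails to be monotone, and we show that the lattice model has to jump over the states where it decreases.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

Let $d\geq2$, and let $G$ be a compact connected Lie group acting orthogonally on $\R^n$ with no nonzero invariant vector. A configuration on the torus $(\Z/L\Z)^d$ consists of a \textit{Higgs field} $\phi_x\in\R^n$ on the sites and a \textit{gauge field} $U_{xy}=U_{yx}^{-1}\in G$ on the edges. Its energy is
\begin{equation}\label{eq:GH}\tag{GH}
H(U,\phi)=\frac1{g^2}\sum_{p}w(U_p)+\frac12\sum_{\{x,y\}}|\phi_x-U_{xy}\phi_y|^2+\sum_x\left(r|\phi_x|^2+\lambda|\phi_x|^4\right),
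\end{equation}
where the sums run over plaquettes, edges and sites, and $U_p$ is the product of the four edge variables around $p$. The label \eqref{eq:GH} stands for \textit{Gauge-Higgs}. The couplings $g$ and $\lambda$ are positive, and $r\in\R$ plays the role of the temperature.

The function $w:G\to[0,\infty)$ is smooth, invariant under conjugation and inversion, and vanishes only at the identity. We assume that $w(e^A)=\frac12|A|^2+O(|A|^3)$ for an invariant Euclidean norm on the Lie algebra $\mathfrak g$. The Wilson action of any faithful representation is of this kind. We write
\[
d\P_L=\frac1{Z_L}e^{-H(U,\phi)}\prod_{\{x,y\}}dU_{xy}\prod_xd\phi_x,
\]
with the normalized Haar measure on $G$. For $G=U(1)$ acting on $\R^2$ and $w(e^{ia})=1-\cos a$, this is scalar electrodynamics, or the Ginzburg-Landau model of a superconductor. For $G=SU(2)\times U(1)$ acting on $\mathbb C^2$, it is the bosonic part of the electroweak theory.

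If fluctuations are ignored, $|\phi|^2$ minimizes the potential in \eqref{eq:GH} and leaves $0$ continuously when $r$ becomes negative. Coleman and Weinberg \cite{CW73} computed the first quantum correction for $d=4$ and $\lambda$ of order $g^4$, and found that it creates a second minimum away from the origin. Halperin, Lubensky and Ma \cite{HLM74} found the same effect for $d=3$, and concluded that the superconducting transition should be of first order. This \textit{fluctuation-induced first-order transition} also underlies the theory of the electroweak transition with a light Higgs boson \cite{KL76}, where it has been confirmed by simulations \cite{KLRS96}.

The rigorous theory has dealt with other aspects of \eqref{eq:GH}. A mass gap is known deep in the Higgs regime \cite{OS78,BBIJ84}. Kennedy and King \cite{KK86} proved the existence of a phase transition in the noncompact abelian model, without determining its order, and the abelian phase diagram is reviewed in \cite{BN87}. More recently, Chatterjee computed the free energy of the pure gauge theory at weak coupling \cite{Cha16}, and obtained a massive Gaussian scaling limit when the Higgs field has a fixed, large length \cite{Cha24}. First-order transitions have been proved for gauge models whose action has a deep and narrow well, namely large-$q$ Potts models \cite{KS82} and their analogues with continuous symmetry \cite{vES05}. To our knowledge, the prediction of \cite{CW73,HLM74} has not been proved for any gauge group.

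We approach it through an idea from a different subject. Guillin, Le Bris and Monmarch\'e \cite{GLM23} study mean-field particle systems whose interaction is evaluated on random batches. The resulting noise has a variance that depends on the state. They observe that a stationary state of their effective noisy dynamics is a stationary state of the noiseless dynamics at a higher temperature, the difference being proportional to that variance. The phase diagram can then be read from the map
\[
\text{effective temperature}\ \longmapsto\ \text{effective temperature}-\text{contribution of the noise in the corresponding state}.
\]
In their model the variance is a Lipschitz function of the temperature. For weak noise this map is therefore increasing, and the transition is merely displaced. In \eqref{eq:GH} the gauge field is also a noise in the interaction, but for $d\leq4$ its variance is not Lipschitz at the Landau critical point, and the map folds back however weak the noise is. This leads to the following question:
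\begin{center}
\textit{Does the fold force a first-order transition in the infinite lattice system, \\ and is the jump the one that was predicted?}
\end{center}

\subsection{The effective potential}

\paragraph{The model without gauge field.} The natural variables are
\begin{equation}\label{eq:scaling}
\tau_x=g^2|\phi_x|^2,\qquad s=\frac r{g^2},\qquad u=\frac\lambda{g^4}.
\end{equation}
The last sum in \eqref{eq:GH} is then $\sum_xW(\tau_x)$, where $W(\tau)=s\tau+u\tau^2$ is the \textit{Landau potential}.

\paragraph{The correction due to the gauge field.} For $v\in\R^n$, let $M_a(v)$, $1\leq a\leq\dim G$, be the eigenvalues of the quadratic form $A\mapsto|Av|^2$ on $\mathfrak g$. They are the squared masses of the gauge field in the constant background $\phi=v/g$. Let $\Delta(q)=\sum_{i=1}^d4\sin^2(q_i/2)$, and let $\int\cdot\,dq$ denote the average over $[-\pi,\pi]^d$. Define
\begin{equation}\label{eq:V}
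\Phi(v)=\frac{d-1}2\sum_a\int\log\left(1+\frac{M_a(v)}{\Delta(q)}\right)dq,\qquad F(\tau)=\min_{|v|^2=\tau}\Phi(v),\qquad V=W+F.
\end{equation}
The function $V$ is the lattice version of the one-loop \textit{effective potential} of \cite{CW73}.

When $G$ acts transitively on the unit sphere, as in the two examples above, $M_a(v)=m_a|v|^2$ for some constants $m_a\geq0$. In that case we set
\begin{equation}\label{eq:star}
h(\tau)=u\tau+\frac{F(\tau)}\tau,\qquad \tau_*=\operatorname*{argmin}_{\tau>0}h(\tau),\qquad s_*=-h(\tau_*).
\end{equation}
Lemma~\ref{lem:maxwell} shows that $\tau_*$ exists and is unique for the parameters considered below. At $s=s_*$, the potential $V$ has the two global minimizers $0$ and $\tau_*$.

\subsection{First-order transition on the lattice}

Gibbs measures on $\Z^d$ are understood in the Dobrushin-Lanford-Ruelle (DLR) sense. For $\alpha>0$, let
\[
u_{\max}(g)=\begin{cases}g^{-\alpha}&\text{if }d\in\{2,3\},\\ \alpha\log(1/g)&\text{if }d=4,\\ \alpha&\text{if }d\geq5.\end{cases}
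\]

\begin{theorem}\label{thm:coexistence}
There exist $\alpha,g_0>0$, depending only on $d$, $G$, $w$ and the representation, with the following property. For all $0<g<g_0$ and all $0<\lambda\leq g^4u_{\max}(g)$, there exist $r_c\in\R$, $\theta>0$ and two translation-invariant Gibbs measures $\mu_-$, $\mu_+$ for \eqref{eq:GH} at $r=r_c$ such that
\[
\mu_-\left(g^2|\phi_0|^2<\theta/2\right)\geq1-e^{-g^{-\alpha}}\qquad\text{and}\qquad\mu_+\left(g^2|\phi_0|^2>\theta\right)\geq1-e^{-g^{-\alpha}}.
\]
\end{theorem}

The two phases are thus distinguished by a local, gauge-invariant observable. For $d\leq4$ the theorem covers every fixed value of $\lambda/g^4$, once $g$ is small enough.

The second result identifies the transition. Let $p(r)=\lim_{L\to\infty}L^{-d}\log Z_L$ be the pressure. It exists by the usual subadditivity argument and is convex in $r$.

\begin{theorem}\label{thm:jump}
Assume that $G$ acts transitively on the unit sphere, and fix $u_0>0$. The objects of Theorem~\ref{thm:coexistence} can be chosen so that the following holds as $g\to0$, uniformly for $u_0\leq u\leq u_{\max}(g)$.
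\begin{itemize}
\item The transition takes place at $r_c=g^2\left(s_*+O(g^\alpha\tau_*)\right)$.
\item The two phases satisfy $g^2\mu_-(|\phi_0|^2)=O(g^\alpha\tau_*)$ and $g^2\mu_+(|\phi_0|^2)=\tau_*\left(1+O(g^\alpha)\right)$.
\item The pressure is not differentiable at $r_c$, and
\[
p'(r_c+)-p'(r_c-)=\frac{\tau_*}{g^2}\left(1+O(g^\alpha)\right).
\]
\end{itemize}
Furthermore, as $u\to\infty$,
\begin{equation}\label{eq:universal}
\sqrt{\tau_*}=\frac{\sum_am_a^{3/2}}{12\pi u}\left(1+O(1/u)\right)\ \text{ if }d=3,\qquad\log\frac1{\tau_*}=\frac{64\pi^2u}{3\sum_am_a^2}+O(1)\ \text{ if }d=4.
\end{equation}
\end{theorem}

\begin{remark}
For $G=U(1)$ there is a single constant $m_1=1$. Let $u\to\infty$ within the allowed range. Then the mass $\sqrt{\tau_*}$ tends to $0$ in lattice units, and the transition becomes weakly first order. For $d=3$ the jump of $|\phi|^2$ is asymptotic to $g^6/(12\pi\lambda)^2$, which is the value given by the cubic term of \cite{HLM74}. For $d=4$ it is of order $g^{-2}\exp\left(-64\pi^2\lambda/(3g^4)\right)$, which is the dimensional transmutation of \cite{CW73}.
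\end{remark}

\begin{remark}
The constants $\alpha$ and $g_0$ are very small, and we have not tried to optimize them. We do not reach the scaling $\lambda\asymp g^2$ of the three-dimensional continuum limit, where a first-order transition is expected only for small $\lambda/g^2$ \cite{DH81,KLRS96}. Nor do we cover the larger range suggested by the renormalization group for $d=4$, or prove anything about the decay of correlations in the two phases.
\end{remark}

\begin{remark}
Apart from the point of view of \cite{GLM23}, we borrow the following tools. Deducing coexistence from a forbidden interval and chessboard estimates goes back to \cite{DS81,KS82}; see also \cite{BK06}. Combining chessboard estimates with a Gaussian free energy is the method of \cite{BCK04,BCN05} for order by disorder. The use of the axial gauge to linearize a nonabelian field in a box follows \cite{Cha16}. One difficulty is that gauges fixed in different boxes do not match. We avoid it by applying the chessboard estimate to the reference product measure (Lemma~\ref{lem:torus}).
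\end{remark}

\noindent The article is organized as follows.
\begin{itemize}
\item Section~\ref{sec:effective} studies the effective potential, first without and then with the gauge noise, and finds the fold.
\item Section~\ref{sec:lattice} shows that the lattice model avoids the fold, and proves Theorems~\ref{thm:coexistence} and~\ref{thm:jump}.
\item Appendix~\ref{app:technical} contains technical lemmas, and Appendix~\ref{app:box} the Gaussian approximation in a box.
\end{itemize}

\section*{Notation}

\paragraph{For the effective potential:}
\begin{itemize}
\item $s,u$: the rescaled temperature and quartic coupling, see \eqref{eq:scaling},
\item $W,\Phi,F,V$: the Landau potential, its corrections and the effective potential, see \eqref{eq:V},
\item $h,\tau_*,s_*$: the quantities describing the transition of $V$, see \eqref{eq:star},
\item $\Sigma_e,\gamma_e$: the strength of the noise and the map between temperatures, see \eqref{eq:Sigma} and \eqref{eq:gamma}.
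\end{itemize}

\paragraph{For the lattice model:}
\begin{itemize}
\item $\E_L$: the expectation under $\P_L$,
\item $H^0\geq0$: the first two sums in \eqref{eq:GH}, and $H^0_\Lambda$: their terms that are contained in $\Lambda$,
\item $Z_L(I)=Z_L\,\P_L(\tau_x\in I\text{ for all }x)$: the constrained partition function,
\item $\ell$-block: a translate of $\{0,\dots,\ell\}^d$ by a vector of $\ell\Z^d$, so that adjacent blocks share a face,
\item $\z_\ell$: the chessboard norm on $\ell$-blocks, see Lemma~\ref{lem:chessboard},
\item $K,\kappa,\theta,\eps$: scales that depend only on $g$ and $d$, see \eqref{eq:scales},
\item $c,C$: positive constants that may change from line to line. They depend only on $d$, $G$, $w$ and the representation, and on $u_0$ when it has been fixed.
\end{itemize}

\section{The homogeneous problem}\label{sec:effective}

\subsection{...without the gauge noise}

At temperature $\tilde s$, the Landau potential $\tilde s\tau+u\tau^2$ has a unique minimizer on $[0,\infty)$. It is $0$ if $\tilde s\geq0$, and
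\[
\tau(\tilde s)=-\frac{\tilde s}{2u}\qquad\text{if }\tilde s<0.
\]
We call it the Landau state at temperature $\tilde s$. It depends continuously on $\tilde s$, and every $\tau>0$ is the Landau state of exactly one temperature.

\subsection{...with the gauge noise}

For a unit vector $e\in\R^n$, let $V_e(\tau)=W(\tau)+\Phi(\sqrt\tau e)$, so that $V=\min_eV_e$. For $\tau>0$ define
\begin{equation}\label{eq:Sigma}
\Sigma_e(\tau)=\frac{d}{d\tau}\Phi(\sqrt\tau e)=\frac{d-1}2\sum_a\int\frac{M_a(e)}{\Delta(q)+\tau M_a(e)}\,dq.
\end{equation}
This quantity is a variance. If we write $U=e^{gA}$ and take for $A$ the Gaussian field with $d-1$ transverse polarizations and squared masses $\tau M_a(e)$, then $2\Sigma_e(\tau)$ is the variance per site of the noise $Ae$. As in \cite{GLM23}, we introduce
\begin{equation}\label{eq:gamma}
\gamma_e(\tilde s)=\tilde s-\Sigma_e(\tau(\tilde s)),\qquad\tilde s<0.
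\end{equation}
The next lemma is the counterpart of the correspondence between stationary states in that paper.

\begin{lemma}\label{lem:correspondence}
Let $\tilde s<0$. The Landau state $\tau(\tilde s)$ is a critical point of $V_e$ if and only if $s=\gamma_e(\tilde s)$. Furthermore, for every $s$,
\[
V_e''(\tau(\tilde s))=2u\,\gamma_e'(\tilde s)=2u+\Sigma_e'(\tau(\tilde s)).
\]
\end{lemma}

\begin{proof}
We have $V_e'(\tau)=s+2u\tau+\Sigma_e(\tau)$, hence $V_e'(\tau(\tilde s))=s-\gamma_e(\tilde s)$. Differentiate in $\tilde s$.
\end{proof}

A state at which $\gamma_e$ decreases is therefore unstable \textit{at every temperature}. To see where this happens, define for $0<\tau\leq1$ the nonincreasing function
\[
b(\tau)=\tau^{-1}\ \ (d=2),\qquad\tau^{-1/2}\ \ (d=3),\qquad\log(2/\tau)\ \ (d=4),\qquad1\ \ (d\geq5).
\]

\begin{lemma}\label{lem:fold}
There exist $c_0,c_1>0$ such that $-\Sigma_e'(\tau)\geq c_0b(\tau)$ for all unit $e$ and $0<\tau\leq1$, and such that the following holds. Assume that $0<\bar\tau\leq1$ and
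\begin{equation}\label{eq:foldcondition}
4u\leq c_0\,b(\bar\tau).
\end{equation}
Then every $\gamma_e$ is decreasing on $[-2u\bar\tau,0)$. Moreover, for all $s\in\R$ and $0<\theta\leq\bar\tau/2$,
\begin{equation}\label{eq:barrier}
\min_{[\theta/2,\theta]}V\geq\min\left(V(0),V(2\theta)\right)+c_1\theta^2.
\end{equation}
\end{lemma}

\begin{proof}
Since $G$ is connected, a vector annihilated by all of $\mathfrak g$ is invariant. Hence $\max_aM_a(e)>0$ for every unit $e$, and by compactness $c\leq\max_aM_a(e)\leq C$. Using $\Delta(q)\leq|q|^2$, we get
\[
-\Sigma_e'(\tau)=\frac{d-1}2\sum_a\int\frac{M_a(e)^2}{(\Delta(q)+\tau M_a(e))^2}\,dq\geq c\int_0^\pi\frac{t^{d-1}}{(t^2+\tau)^2}\,dt\geq c_0b(\tau).
\]
Under \eqref{eq:foldcondition}, it follows that $2u\gamma_e'\leq-c_0b(\bar\tau)/2\leq-c_0/4$ on $[-2u\bar\tau,0)$. By Lemma~\ref{lem:correspondence}, each function $V_e(\tau)+c_0\tau^2/8$ is concave on $[0,\bar\tau]$. So is their minimum $V(\tau)+c_0\tau^2/8$. Thus, for $0\leq\tau\leq2\theta$,
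\[
V(\tau)\geq\min\left(V(0),V(2\theta)\right)+\frac{c_0}8\,\tau(2\theta-\tau),
\]
which gives \eqref{eq:barrier}.
\end{proof}

We now locate the transition of $V$.

\begin{lemma}\label{lem:maxwell}
Assume that $G$ acts transitively on the unit sphere, that $u\geq u_0$, and that \eqref{eq:foldcondition} holds. Then $h$ has a unique minimizer $\tau_*$, and
\[
\bar\tau\leq\tau_*\leq C,\qquad|s_*|\leq u+C,\qquad h(\tau)-h(\tau_*)\geq c\min\left(1,(\tau-\tau_*)^2\right)\quad\text{for all }\tau>0.
\]
Furthermore, \eqref{eq:universal} holds.
\end{lemma}

\begin{proof}
Here $\Sigma=\Sigma_e$ does not depend on $e$, and $h(\tau)=u\tau+\int_0^1\Sigma(t\tau)\,dt$. Thus
\[
h'(\tau)=u+\int_0^1t\,\Sigma'(t\tau)\,dt,\qquad h''(\tau)=\int_0^1t^2\,\Sigma''(t\tau)\,dt.
\]
By \eqref{eq:Sigma}, $h''$ is positive, decreasing and independent of $u$. Lemma~\ref{lem:fold} gives $h'(\bar\tau)\leq u-c_0b(\bar\tau)/2<0$, and $h$ tends to infinity at infinity. So there is a unique minimizer, and it is larger than $\bar\tau$. The inequalities $u\tau_*\leq h(\tau_*)\leq h(1)=u+F(1)$ bound both $\tau_*$ and $s_*$. Then $h''\geq c$ on $(0,\tau_*+1]$, and convexity yields the lower bound on $h-h(\tau_*)$.

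For $d\in\{3,4\}$, replacing $\Delta(q)$ by $|q|^2$ changes $(\Delta(q)+y)^{-2}$ by at most $C|q|^{-2}$, which is integrable. Hence, for bounded $y>0$,
\[
\int\frac{dq}{(\Delta(q)+y)^2}=\frac1{8\pi\sqrt y}+O(1)\quad(d=3),\qquad\int\frac{dq}{(\Delta(q)+y)^2}=\frac{\log(1/y)}{16\pi^2}+O(1)\quad(d=4).
\]
The equation $h'(\tau_*)=0$ becomes, respectively,
\[
u=\frac{\sum_am_a^{3/2}}{12\pi\sqrt{\tau_*}}+O(1)\qquad\text{and}\qquad u=\frac{3\sum_am_a^2}{64\pi^2}\log\frac1{\tau_*}+O(1),
\]
which is \eqref{eq:universal}.
\end{proof}

\begin{remark}
By Lemma~\ref{lem:correspondence}, the ordered state $\tau_*$ is the Landau state at the effective temperature $s_*+\Sigma(\tau_*)<0$. For $d\geq3$, the disordered state has the effective temperature $s_*+\Sigma(0+)=h(0+)-h(\tau_*)>0$. The two phases can coexist because the ordered one damps the noise, and so is colder.
\end{remark}

\section{The lattice model and its Gibbs measures}\label{sec:lattice}

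We now turn to \eqref{eq:GH}. Set
\begin{equation}\label{eq:scales}
K=\left\lfloor g^{-1/(4d+8)}\right\rfloor,\qquad\kappa=K^{1/5},\qquad\theta=K^{-1/6},\qquad\eps=\theta^3=K^{-1/2}.
\end{equation}
Notice that $\log(1/g)\leq C\log K$, that $\kappa^2/K=o(\eps)$ and that $\kappa\theta=K^{1/30}$. Throughout this section $g$ is small enough, and
\begin{equation}\label{eq:standing}
|s|\leq\kappa,\qquad0<u\leq\kappa.
\end{equation}
The size $L$ runs through the factorials $j!$ with $j\geq2K+2$. In particular it is a multiple of $2K$ and of $K+1$. All estimates are uniform in $L$, $s$ and $u$.

\subsection{Some estimates on the partition functions}

Let $\Lambda=\{0,\dots,K\}^d$. For $v\in\R^n$, fix $\phi_0=v/g$ and define
\[
Y(v)=\int e^{-H_\Lambda^0}\prod_{\{x,y\}\subset\Lambda}dU_{xy}\prod_{x\in\Lambda\setminus\{0\}}d\phi_x.
\]
Let $Y^*(v)$ be the same integral, restricted to the configurations with $\left|\tau_x-|v|^2\right|\leq1/K$ for all $x\in\Lambda$. The proof of the next lemma is postponed to Appendix~\ref{app:box}.

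\begin{lemma}\label{lem:box}
There is a number $P=P(g)$, with $|P|\leq C\log K$, such that for all $v$ with $|v|^2\leq2\kappa$,
\[
Y(v)-Y^*(v)\leq e^{-K^{2d}}\qquad\text{and}\qquad\left|K^{-d}\log Y^*(v)-P+\Phi(v)\right|\leq C\,\frac{\log K}K.
\]
\end{lemma}

We transfer this estimate to arbitrarily large tori.

\begin{lemma}\label{lem:torus}
For every nonempty compact set $I\subset[0,\kappa]$,
\[
L^{-d}\log Z_L(I)\leq P-\min_IV+\eps\qquad\text{and}\qquad L^{-d}\log Z_L\geq P-\min_{[0,\kappa]}V-\eps.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:standing}, $|W'|\leq C\kappa^2$ and $|W|\leq C\kappa^3$ on $[0,2\kappa]$.

\medskip\noindent\textbf{Upper bound.} Partition the sites of the torus into disjoint translates of $\Lambda$, and discard the terms of $H^0$ that are not contained in one of them. These terms are nonnegative, and the edges between translates then integrate to $1$. By Lemma~\ref{lem:box},
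\[
Z_L(I)^{|\Lambda|/L^d}\leq\int_{\{\tau_0\in I\}}\left(Y^*(g\phi_0)\,e^{-|\Lambda|\left(W(\tau_0)-C\kappa^2/K\right)}+e^{-K^{2d}+C\kappa^3|\Lambda|}\right)d\phi_0.
\]
Lemma~\ref{lem:regularity} gives $0\leq\Phi(g\phi_0)\leq C\log K$. The first term is therefore at least $\exp(-CK^{d+1})$, and it dominates the second. Since $|\Lambda|=K^d(1+O(1/K))$ and $\Phi(g\phi_0)\geq F(\tau_0)$, it is at most
\[
\exp\left(|\Lambda|\left(P-V(\tau_0)+C\kappa^2/K\right)\right).
\]
The domain of integration has volume at most $K^C$, and the upper bound follows.

\medskip\noindent\textbf{Lower bound.} Let $\tau$ minimize $V$ on $[0,\kappa]$, and choose $v$ with $|v|^2=\tau$ and $\Phi(v)=F(\tau)$. Let $\E^0$ be the expectation for the product measure under which the $U_{xy}$ are Haar distributed and the $\phi_x$ are uniform on the ball $\{g^2|\phi|^2\leq2\kappa\}$. The volume $\omega$ of this ball satisfies $|\log\omega|\leq C\log K$. For a $K$-block $B$, let
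\[
f_B=e^{-H_B^0}\,\mathbf 1\left\{|\tau_x-\tau|\leq2/K\text{ for all }x\in B\right\}.
\]
Every term of $H^0$ is contained in at least one block, so $H^0\leq\sum_BH_B^0$. Hence
\[
Z_L\geq\omega^{L^d}e^{-L^d\left(W(\tau)+C\kappa^2/K\right)}\,\E^0\Big[\prod_Bf_B\Big].
\]
The functions $f_B$ are the reflections of $f_\Lambda$. We apply Lemma~\ref{lem:chessboard} to the product measure, with $f_\Lambda$ in one block and the constant $1$ in all the others. This gives
\[
\E^0\Big[\prod_Bf_B\Big]\geq\left(\E^0f_\Lambda\right)^{(L/K)^d}.
\]
If $|\phi_0-v/g|\leq1$, then $|\tau_0-\tau|\leq1/K$, and $|\Phi(g\phi_0)-\Phi(v)|\leq1/K$ by Lemma~\ref{lem:regularity}. Therefore
\[
\E^0f_\Lambda\geq\omega^{-|\Lambda|}\int_{\{|\phi_0-v/g|\leq1\}}Y^*(g\phi_0)\,d\phi_0\geq\omega^{-K^d}\exp\left(K^d(P-F(\tau))-CK^{d-1}\log K\right).
\]
Combining the last three displays concludes the proof.
\end{proof}

We also need some cruder estimates. Call an edge $\{x,y\}$ \textit{steep} if $\min(\tau_x,\tau_y)\leq\kappa$ and $|\tau_x-\tau_y|>K^{-2}$. Let $S_\ell$ be the event that the block $\{0,\dots,\ell\}^d$ contains a steep edge. From now on, $\z_\ell$ refers to $\P_L$.

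\begin{lemma}\label{lem:apriori}
We have $Z_L\geq K^{-CL^d}$ and, with $s_-=\max(-s,0)$,
\begin{equation}\label{eq:moment}
\log\E_Le^{\tau_0}\leq C\log K+C\,\frac{(1+s_-)^2}u.
\end{equation}
Furthermore, $\z_K(S_K)\leq K^de^{-1/g}$.
\end{lemma}

\begin{proof}
If $|\phi_x|\leq1$ for all $x$, and every $U_{xy}$ is within distance $g$ of the identity, then $H\leq CL^d$. This gives the bound on $Z_L$.

\medskip\noindent\textbf{Moment bound.} Lemma~\ref{lem:chessboard} with $\ell=1$, together with $H^0\geq0$, yields
\[
\E_Le^{\tau_0}\leq\left(\E_Le^{2^d\sum_x\tau_x}\right)^{1/L^d}\leq K^C\int e^{(2^d-s)\tau_0-u\tau_0^2}\,d\phi_0.
\]
The exponent is at most $-\tau_0+(2^d+1+s_-)^2/(4u)$, and $\int e^{-\tau_0}d\phi_0\leq K^C$. This proves \eqref{eq:moment}.

\medskip\noindent\textbf{Steep edges.} Assume that every $1$-block contains a steep edge, and let $D=\sum_{\{x,y\}}(\sqrt{\tau_x}-\sqrt{\tau_y})^2$. On a steep edge we have $|\sqrt{\tau_x}-\sqrt{\tau_y}|\geq K^{-3}$, so $D\geq cK^{-6}L^d$. Every $1$-block also has a site with $\tau_x\leq\kappa$, so
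\[
\sum_x\tau_x\leq2\kappa L^d+CD.
\]
Since the action of $G$ is orthogonal, $|\phi_x-U_{xy}\phi_y|\geq\big||\phi_x|-|\phi_y|\big|$. Thus
\[
H\geq\frac D{2g^2}-\kappa\sum_x\tau_x\geq\frac D{4g^2}-4\kappa^2L^d+\sum_x\tau_x.
\]
Integrating and dividing by $Z_L$, we obtain $\z_1(S_1)\leq K^C\exp\left(4\kappa^2-cK^{-6}g^{-2}\right)\leq e^{-1/g}$.

If every $K$-block contains a steep edge, we can select in each of them one of its $K^d$ unit blocks that does. A union bound over these choices and Lemma~\ref{lem:chessboard} give $\z_K(S_K)\leq K^d\z_1(S_1)$.
\end{proof}

\subsection{Forbidden values}

We say that a nonempty compact set $I\subset[0,\kappa-1]$ is \textit{forbidden} if
\[
\min_IV\geq\min_{[0,\kappa]}V+4\eps.
\]
Let $E_I$ be the event that $\tau_x\in I$ for some $x\in\Lambda$.

\begin{lemma}\label{lem:forbidden}
If $I$ is forbidden, then $\z_K(E_I\cup S_K)\leq e^{-K}$. In particular, $\P_L(\tau_0\in I)\leq e^{-K}$.
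\end{lemma}

\begin{proof}
Let $I'=\{\tau\geq0:\dist(\tau,I)\leq d/K\}$, which is contained in $[0,\kappa]$. Two sites of $\Lambda$ are joined by a path of at most $dK$ edges. Following such paths, we see that on $E_I\setminus S_K$ we have $\tau_x\in I'$ for all $x\in\Lambda$. By Lemma~\ref{lem:regularity},
\[
\min_{I'}V\geq\min_IV-C\kappa^2/K-CK^{-3/4}\geq\min_IV-\eps.
\]
The subadditivity of $\z_K$ and Lemmas~\ref{lem:torus} and~\ref{lem:apriori} now give
\[
\z_K(E_I\cup S_K)\leq\left(\frac{Z_L(I')}{Z_L}\right)^{(K/L)^d}+\z_K(S_K)\leq e^{-\eps K^d}+K^de^{-1/g}\leq e^{-K}.\qedhere
\]
\end{proof}

\subsection{Phase coexistence}\label{sec:coexistence}

Let $\bar\tau=K^{-1/100}$. By the definition of $b$, we can choose $\alpha\in(0,\frac1{4d+8})$ so small that, for all small $g$,
\begin{equation}\label{eq:alpha}
4u_{\max}(g)\leq c_0b(\bar\tau)\qquad\text{and}\qquad2\theta\leq g^\alpha\bar\tau.
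\end{equation}
Let $0<u\leq u_{\max}(g)$. Then \eqref{eq:foldcondition} holds, and $u\leq CK^{1/100}\leq\kappa$. Define $\chi_x=\mathbf 1\{\tau_x>\theta\}$, and call a $K$-block \textit{mixed} if $\chi$ is not constant on it. We establish the following facts in turn.

\begin{itemize}
\item \textbf{Mixed blocks are rare at every temperature.} Since $\eps=\theta^3$, inequality \eqref{eq:barrier} shows that $[\theta/2,\theta]$ is forbidden for all $s\in[-\kappa,\kappa]$. A mixed block contains an edge with $\tau_x\leq\theta<\tau_y$. Either this edge is steep, or $\tau_x\in[\theta/2,\theta]$. By Lemmas~\ref{lem:forbidden} and~\ref{lem:chessboard}, for distinct blocks $B_1,\dots,B_j$,
\begin{equation}\label{eq:mixed}
\P_L(B_1,\dots,B_j\text{ are all mixed})\leq e^{-Kj}.
\end{equation}

\item \textbf{There is a temperature at which both values of $\chi_0$ are equally likely.} Take first $s=-\kappa$. Then $V\geq-\kappa\theta$ on $[0,\theta]$, whereas $V(2\theta)\leq-2\kappa\theta+C$. So $[0,\theta]$ is forbidden, and $\P_L(\chi_0=0)\leq e^{-K}$.

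Take now $s=\kappa$. Using $H\geq\kappa\sum_x\tau_x$ and the lower bound on $Z_L$ from Lemma~\ref{lem:apriori}, we get
\[
\z_K(\chi\equiv1\text{ on }\Lambda)\leq\left(K^Ce^{-(\kappa-1)\theta}\right)^{K^d}\leq e^{-K}.
\]
With \eqref{eq:mixed}, this gives $\P_L(\chi_0=1)\leq2e^{-K}$. By continuity in $s$, there is $s_L\in(-\kappa,\kappa)$ at which $\P_L(\chi_0=1)=1/2$.

\item \textbf{These measures have an infinite-volume limit.} Keep $g$ and $u$ fixed, and extend the configurations periodically to $\Z^d$. By \eqref{eq:moment}, the measures $\P_L$ at $s=s_L$ are tight. Along a subsequence, $s_L$ converges to some $s_c$ and the measures converge to a translation-invariant measure $\mu$. We set $r_c=g^2s_c$.

The interaction has finite range, and by dominated convergence the finite-volume Gibbs kernels are continuous in $s$ and in the boundary condition. So $\mu$ is a Gibbs measure at $r_c$. In particular the law of $\tau_x$ has no atom. Hence $\mu(\chi_0=1)=1/2$, $\mu(\tau_0\in[\theta/2,\theta])\leq e^{-K}$, and \eqref{eq:mixed} holds for $\mu$.

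\item \textbf{The limit has long-range order.} Consider two blocks in a common coordinate plane of blocks, which we identify with $\Z^2$. Suppose that no nearest-neighbour path of unmixed blocks in this plane joins them. Then one of the two is mixed, or one of them is surrounded by a circuit of mixed blocks, or there is an infinite self-avoiding path of mixed blocks. Here circuits and paths of mixed blocks may use diagonal steps. By \eqref{eq:mixed}, the last event has probability $0$, and the other two have total probability at most $C\sum_{j\geq1}j8^je^{-Kj}\leq Ce^{-K}$.

Adjacent blocks share sites, so $\chi$ is constant along a path of unmixed blocks. Since one can go from any block to any other by at most $d$ moves parallel to the axes,
\begin{equation}\label{eq:LRO}
\mu(\chi_x\neq\chi_y)\leq Ce^{-K}\qquad\text{for all }x,y\in\Z^d.
\end{equation}

\item \textbf{The limit splits into two phases.} Let $\bar\chi$ be the upper limit of the averages of $\chi_x$ over the cubes $\{-j,\dots,j\}^d$. It is translation-invariant and tail-measurable. By the ergodic theorem, it is almost surely a limit, and it is the conditional expectation of $\chi_0$ given the invariant events. Averaging \eqref{eq:LRO} over $x$ and $y$ gives $\mu\left(\bar\chi(1-\bar\chi)\right)\leq Ce^{-K}$. With $\Omega_+=\{\bar\chi>1/2\}$ and $\Omega_-=\{\bar\chi\leq1/2\}$, we deduce
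\[
\mu(\Omega_-\cap\{\chi_0=1\})+\mu(\Omega_+\cap\{\chi_0=0\})=\mu\left(\min(\bar\chi,1-\bar\chi)\right)\leq Ce^{-K}.
\]
Since $\mu(\chi_0=1)=1/2$, this implies $\mu(\Omega_\pm)\geq1/3$. Conditioning on a tail event preserves the DLR equations. Thus $\mu_\pm=\mu(\cdot\,|\,\Omega_\pm)$ are translation-invariant Gibbs measures, and
\begin{equation}\label{eq:phases}
\mu_\pm\leq3\mu,\qquad\mu_-(\tau_0\geq\theta/2)\leq Ce^{-K},\qquad\mu_+(\tau_0\leq\theta)\leq Ce^{-K}.
\end{equation}
\end{itemize}
As $Ce^{-K}\leq e^{-g^{-\alpha}}$ for small $g$, Theorem~\ref{thm:coexistence} is proved.

\subsection{Location and size of the jump}

We keep the construction of Section~\ref{sec:coexistence}, and now assume that the action is transitive and that $u\geq u_0$. By Lemma~\ref{lem:maxwell} and \eqref{eq:alpha}, we have $2\theta\leq g^\alpha\tau_*$, $\tau_*\leq C$ and $|s_*|\leq CK^{1/100}$. For $\tau>0$ we can write
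\[
V(\tau)=\tau\left(s-s_*+h(\tau)-h(\tau_*)\right).
\]
For $s\geq s_*-1$, the right-hand side of \eqref{eq:moment} is at most $CK^{1/50}$. Hence, for such $s$,
\begin{equation}\label{eq:tail}
\E_L\left[\tau_0\mathbf 1\{\tau_0>\kappa-1\}\right]\leq\kappa e^{-(\kappa-1)}\,\E_Le^{\tau_0}\leq e^{-\kappa/2}.
\end{equation}

\begin{itemize}
\item \textbf{The transition is close to $s_*$.} If $s\leq s_*-4\theta^2$, then
\[
\min_{[0,\theta]}V-V(\tau_*)\geq(\tau_*-\theta)(s_*-s)\geq4\eps,
\]
so $[0,\theta]$ is forbidden. If $s\geq s_*+4\theta^2$, then $V\geq4\eps=V(0)+4\eps$ on $[\theta,\kappa-1]$, so this interval is forbidden. By Lemma~\ref{lem:forbidden} and \eqref{eq:tail}, in neither case can we have $\P_L(\chi_0=1)=1/2$. Thus $|s_L-s_*|\leq4\theta^2$, and $|s_c-s_*|\leq4\theta^2$.

\item \textbf{The two phases are close to $0$ and $\tau_*$.} By Lemma~\ref{lem:maxwell}, there is a constant $C_1$ such that $h-h(\tau_*)\geq9\theta^2$ on
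\[
I=\left\{\tau\in[\theta,\kappa-1]:|\tau-\tau_*|\geq C_1\theta\right\}.
\]
For $|s-s_*|\leq5\theta^2$ we then have $V\geq4\eps$ on $I$, so $I$ is forbidden. Lemma~\ref{lem:forbidden} and \eqref{eq:tail} give
\begin{equation}\label{eq:meanL}
0\leq\E_L\tau_0\leq\tau_*+C\theta\qquad\text{whenever }|s-s_*|\leq5\theta^2.
\end{equation}
In the limit they also give $\mu(\tau_0\in I)\leq e^{-K}$ and, by Fatou's lemma, $\mu\left(\tau_0\mathbf 1\{\tau_0>\kappa-1\}\right)\leq e^{-\kappa/2}$. Together with \eqref{eq:phases}, this yields
\begin{equation}\label{eq:means}
\mu_-(\tau_0)\leq C\theta\qquad\text{and}\qquad\mu_+(\tau_0)\geq\tau_*-C\theta.
\end{equation}

\item \textbf{The derivative of the pressure jumps.} Let $\tilde p(s)=p(g^2s)$. Fix $\ell\geq1$, and for $x\in\{0,\dots,\ell\}^d$ let $a_x$ be the inverse of the number of $\ell$-blocks that contain $x$. Then $\sum_xa_x=\ell^d$. For $t\in\R$ and $L$ large, Lemma~\ref{lem:chessboard} gives
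\[
\E_L\exp\Big(t\sum_xa_x\tau_x\Big)\leq\left(\frac{Z_L|_{s=s_L-t}}{Z_L|_{s=s_L}}\right)^{(\ell/L)^d}\qquad\text{at }s=s_L.
\]
The convex functions $s\mapsto L^{-d}\log Z_L$ converge locally uniformly. We let $L\to\infty$ along the subsequence, and use Fatou's lemma, $\mu_\pm\leq3\mu$ and Jensen's inequality. We obtain
\[
t\,\ell^d\mu_\pm(\tau_0)\leq\log3+\ell^d\left(\tilde p(s_c-t)-\tilde p(s_c)\right).
\]
Letting $\ell\to\infty$ shows that both numbers $-\mu_\pm(\tau_0)$ are subgradients of $\tilde p$ at $s_c$. On the other hand, $\partial_s(L^{-d}\log Z_L)=-\E_L\tau_0$, and \eqref{eq:meanL} holds in a neighbourhood of $s_c$. With \eqref{eq:means}, we conclude that
\[
0\leq-\tilde p'(s_c+)\leq\mu_-(\tau_0)\leq C\theta,\qquad\tau_*-C\theta\leq\mu_+(\tau_0)\leq-\tilde p'(s_c-)\leq\tau_*+C\theta.
\]
\end{itemize}
Since $\theta\leq g^\alpha\tau_*$, and \eqref{eq:universal} was obtained in Lemma~\ref{lem:maxwell}, Theorem~\ref{thm:jump} is proved.

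\appendix

\section{Technical lemmas}\label{app:technical}

We first state the chessboard estimate of \cite{FILS78}; see also \cite[Section~5]{Bis09}, and \cite{KS82} for its use with edge variables. A reflection $\vartheta$ in a hyperplane of sites acts on configurations by $(\vartheta\phi)_x=\phi_{\vartheta x}$ and $(\vartheta U)_{xy}=U_{\vartheta x\,\vartheta y}$. Both $\P_L$ and the product measure of Lemma~\ref{lem:torus} are invariant under these reflections. Given the variables in the two hyperplanes fixed by $\vartheta$, the two halves of the torus are independent, because no edge or plaquette crosses a hyperplane of sites. Both measures are therefore reflection positive, which is the hypothesis of the estimate.

\begin{lemma}[Chessboard estimate]\label{lem:chessboard}
Let $\E$ be the expectation for one of these two measures, and let $L$ be a multiple of $2\ell$. For a nonnegative function $f$ of the sites and edges of $\{0,\dots,\ell\}^d$, let $\vartheta_Bf$ be its image in the $\ell$-block $B$ under successive reflections in faces of blocks, and let
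\[
\z_\ell(f)=\Big(\E\prod_B\vartheta_Bf\Big)^{(\ell/L)^d}.
\]
Then, for distinct blocks $B_1,\dots,B_j$ and nonnegative functions $f_1,\dots,f_j$,
\[
\E\prod_{i=1}^j\vartheta_{B_i}f_i\leq\prod_{i=1}^j\z_\ell(f_i).
\]
\end{lemma}

We identify events with their indicator functions. Expanding $\prod_B\vartheta_B(\mathbf 1_E+\mathbf 1_{E'})$ and applying the lemma to each term gives the subadditivity $\z_\ell(E\cup E')\leq\z_\ell(E)+\z_\ell(E')$.

\begin{lemma}\label{lem:regularity}
For all $v,v'\in\R^n$ and $\tau,\tau'\geq0$, we have $0\leq\Phi(v)\leq C\log(2+|v|)$ and
\[
|\Phi(v)-\Phi(v')|\leq C\big(|v-v'|\,(|v|+|v'|)\big)^{3/4},\qquad|F(\tau)-F(\tau')|\leq C|\tau-\tau'|^{3/4}.
\]
\end{lemma}

\begin{proof}
The first bound follows from $\log(1+M/\Delta)\leq\log(1+M)+\log(1+1/\Delta)$. For the second, order the eigenvalues. The min-max principle gives $|M_a(v)-M_a(v')|\leq C|v-v'|(|v|+|v'|)$. We then use
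\[
\left|\log\Big(1+\frac M\Delta\Big)-\log\Big(1+\frac{M'}\Delta\Big)\right|\leq\log\Big(1+\frac{|M-M'|}\Delta\Big)\leq C\,\frac{|M-M'|^{3/4}}{\Delta^{3/4}},
\]
and the integrability of $\Delta^{-3/4}$ for $d\geq2$. The bound on $F$ follows by taking $v=\sqrt\tau e$ and $v'=\sqrt{\tau'}e$, and minimizing over $e$.
\end{proof}

The last lemma computes a Gaussian integral on $\Lambda=\{0,\dots,K\}^d$. Let $T$ be the spanning tree of $\Lambda$ in which the path from $0$ to $x$ increases the first coordinate, then the second, and so on. Consider pairs $\xi=(A,\psi)$, where $A_{xy}=-A_{yx}\in\mathfrak g$ vanishes on the edges of $T$, and $\psi_x\in\R^n$ vanishes at $x=0$. Let $(\curl A)_p$ be the sum of $A$ around the plaquette $p$, and define
\[
Q_v(\xi)=\frac12\sum_{p\subset\Lambda}|(\curl A)_p|^2+\frac12\sum_{\{x,y\}\subset\Lambda}|\psi_y-\psi_x+A_{xy}v|^2,\qquad\mathcal I(v)=\int e^{-Q_v(\xi)}\,d\xi.
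\]

\begin{lemma}\label{lem:determinant}
For $|v|^2\leq2\kappa$, the integral $\mathcal I(v)$ is finite and
\[
\log\frac{\mathcal I(0)}{\mathcal I(v)}=K^d\,\Phi(v)+O(K^{d-1}\log K).
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection of edge functions onto the orthogonal complement of the gradients. The gradient part of $Av$ can be absorbed by a translation of $\psi$. Integrating over $\psi$ thus replaces the second sum in $Q_v$ by $\frac12\sum|(\Pi A)_{xy}v|^2$, up to a factor independent of $v$. Every edge function is, in a unique way, the sum of a gradient and of a function vanishing on $T$. So $A\mapsto\Pi A$ is a linear bijection onto the range of $\Pi$, and it preserves the curl. It remains to diagonalize $\sum_p|(\curl A)_p|^2$ on this range, for real-valued $A$.

On the path $\{0,\dots,K\}$, the gradient has singular values $\sigma_j=2\sin\frac{\pi j}{2(K+1)}$. This means that there are orthonormal bases $(f_j)_{0\leq j\leq K}$ of site functions and $(\tilde f_j)_{1\leq j\leq K}$ of edge functions with $\nabla f_0=0$ and $\nabla f_j=\sigma_j\tilde f_j$. Taking tensor products, the edge functions on $\Lambda$ split into orthogonal sectors indexed by $k\in\{0,\dots,K\}^d\setminus\{0\}$. The sector $k$ has one coordinate $z_i$ for each direction $i$ with $k_i\neq0$, and we let $\nu(k)$ be the number of these directions. In this sector the gradients are the multiples of $\sigma=(\sigma_{k_i})_i$, and the squared norm of the curl is
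\[
\sum_{i<j}(\sigma_{k_i}z_j-\sigma_{k_j}z_i)^2=|\sigma|^2|z|^2-(\sigma\cdot z)^2.
\]
The curls of different sectors are orthogonal. So the eigenvalues on the range of $\Pi$ are $|\sigma|^2=\Delta\big(\frac{\pi k}{K+1}\big)$, with multiplicity $\nu(k)-1$. After diagonalizing $A\mapsto|Av|^2$ on $\mathfrak g$, we obtain
\[
\log\frac{\mathcal I(0)}{\mathcal I(v)}=\frac12\sum_a\sum_{k\neq0}(\nu(k)-1)\log\left(1+\frac{M_a(v)}{\Delta\big(\frac{\pi k}{K+1}\big)}\right).
\]
Each term is $O(\log K)$, and $\nu(k)=d$ except for $O(K^{d-1})$ values of $k$. The function $\log(1+M_a(v)/\Delta(q))$ is nonincreasing in each coordinate on $[0,\pi]^d$, and its average over the cell $[0,\frac\pi{K+1}]^d$ is $O(\log K)$. Comparing its integral with the upper and lower Riemann sums concludes the proof.
\end{proof}

\section{Proof of Lemma~\ref{lem:box}}\label{app:box}

We equip $G$ with the bi-invariant distance associated with the norm on $\mathfrak g$. The assumptions on $w$ imply $w(U)\geq c\dist(U,1)^2$.

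\paragraph{Gauge fixing.} Given the values of $U$ on the tree $T$, there is a unique family $(\eta_x)\in G^\Lambda$ with $\eta_0=1$ such that the transformation
\[
U_{xy}\mapsto\eta_xU_{xy}\eta_y^{-1},\qquad\phi_x\mapsto\eta_x\phi_x
\]
sends these values to the identity. This transformation preserves $H_\Lambda^0$, every $\tau_x$, the value $\phi_0$, and the reference measure of the remaining variables. We may therefore set $U=1$ on $T$ in both $Y(v)$ and $Y^*(v)$. We write
\[
U_{xy}=e^{gA_{xy}}\quad\text{with}\quad g|A_{xy}|=\dist(U_{xy},1),\qquad\phi_x=\frac vg+\psi_x.
\]
Let $\xi=(A,\psi)$, and let $\|\xi\|$ be the largest of the numbers $|A_{xy}|$ and $|\psi_x|$.

\paragraph{The energy controls the fields.} Consider an edge from $x$ to $y$ in the positive direction $i$. The tree path from $0$ to $x$, followed by this edge, becomes the tree path from $0$ to $y$ if we move its last step backwards past the steps in directions larger than $i$. This takes at most $dK$ exchanges, each across one plaquette of $\Lambda$. Hence $U_{xy}$ is a product of at most $dK$ conjugates of variables $U_p^{\pm1}$, and
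\[
\dist(U_{xy},1)\leq dK\max_p\dist(U_p,1)\leq CKg\sqrt{H_\Lambda^0}.
\]
Summing along the tree, where $U=1$, also gives $|\psi_x|\leq dK\sqrt{2H_\Lambda^0}$. The same two arguments apply to $Q_v$, with sums in place of products. Therefore
\begin{equation}\label{eq:coercive}
H_\Lambda^0\geq cK^{-2}\|\xi\|^2\qquad\text{and}\qquad cK^{-2}\|\xi\|^2\leq Q_v(\xi)\leq CK^{d+1}\|\xi\|^2,
\end{equation}
where the last inequality uses $|v|^2\leq2\kappa$. There are $O(K^d)$ real variables, so $|\log\mathcal I(v)|\leq CK^d\log K$.

\paragraph{Large fields.} Let $\mathcal B=\{\|\xi\|\leq K^{d+2}\}$. Outside $\mathcal B$, \eqref{eq:coercive} shows that $H_\Lambda^0$ and $Q_v$ are both at least $cK^{2d+2}+cK^{-2}\|\xi\|^2$. The contribution of the complement of $\mathcal B$ to either $Y(v)$ or $\mathcal I(v)$ is thus at most
\begin{equation}\label{eq:largefield}
e^{-cK^{2d+2}}K^{CK^d}\leq e^{-K^{2d}}.
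\end{equation}
On $\mathcal B$ we have $\left|\tau_x-|v|^2\right|\leq CgK^{d+3}\leq1/K$. This proves the bound on $Y(v)-Y^*(v)$.

\paragraph{Small fields.} On $\mathcal B$, Taylor's formula gives
\begin{align*}
g^{-2}w(U_p)&=\tfrac12|(\curl A)_p|^2+O\left(g\|\xi\|^3\right),\\
U_{xy}\phi_y-\phi_x&=\psi_y-\psi_x+A_{xy}v+O\left(g(1+|v|)\|\xi\|^2\right).
\end{align*}
Summing over plaquettes and edges, and using \eqref{eq:scales}, we get
\[
\left|H_\Lambda^0-Q_v(\xi)\right|\leq Cg\,\kappa\,K^dK^{3(d+2)}\leq CgK^{4d+7}\leq\frac CK.
\]
The exponential map is a diffeomorphism near the origin. On $\mathcal B$, the Haar measure of each edge outside $T$ is therefore $c_G\,g^{\dim G}\left(1+O(gK^{d+2})\right)dA_{xy}$, for a constant $c_G>0$. Let $N=O(K^d)$ be the number of these edges, and $J=(c_G\,g^{\dim G})^N$. Since $|\log J|$ and $|\log\mathcal I(v)|$ are at most $CK^d\log K$, the error \eqref{eq:largefield} is negligible, and
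\[
Y^*(v)=\left(1+O(1/K)\right)J\,\mathcal I(v).
\]
We set $P=K^{-d}\log\left(J\,\mathcal I(0)\right)$. Then $|P|\leq C\log K$, and Lemma~\ref{lem:determinant} concludes the proof. \qed

\end{document}
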